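\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Zeros of Epstein zeta functions]{All but finitely many Epstein zeta functions vanish in their half-plane of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

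\begin{abstract}
The Epstein zeta function of a positive definite real quadratic form in $n$ variables converges absolutely for $\re s>n/2$. We show that it has zeros in this half-plane, apart from finitely many forms up to similarity, in all dimensions together. The binary exceptions are the thirteen forms of class number one, and no other form in two or more variables can satisfy the Riemann hypothesis. The proof starts from the argument by which Alon, Cohen and Vinzant pass from real-rooted exponential polynomials to polynomials without zeros in a polydisc.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Epstein zeta function} of a positive definite real quadratic form $Q$ in $n$ variables is
\[
\zeta_Q(s)=\sum_{x\in\Z^n\setminus\{0\}}Q(x)^{-s},\qquad \re s>n/2 .
\]
It continues to $\C$ with one simple pole, at $s=n/2$, and has a functional equation centred at $\re s=n/4$. Two forms are \emph{similar} if they differ by a positive scalar and a change of variables in $\mathrm{GL}_n(\Z)$. We call $Q$ \emph{rational} if it is similar to a form with integer coefficients, and \emph{zero-free} if $\zeta_Q(s)\neq0$ whenever $\re s>n/2$.

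An Euler product can make a form zero-free. For instance, $x_1^2+x_2^2$ has zeta function $4\zeta(s)L(s,\chi_{-4})$, and the $E_8$ form has zeta function $240\,\zeta(s)\zeta(s-3)$. We prove that there is no other mechanism, and that this one occurs only finitely often.

\begin{thm}\label{thm:main}
Let $Q$ be a zero-free form in $n\ge2$ variables.
\begin{enumerate}
\item The form $Q$ is rational and $n=2k$ is even. If $Q$ is scaled to be integral and primitive, then
\[
\zeta_Q(s)=D(s)\,\zeta(s-k+1)\,L(s,\epsilon)
\]
for a Dirichlet polynomial $D$ and a primitive real Dirichlet character $\epsilon$, possibly trivial.
\item We have $n\le36$, and $Q$ belongs to one of finitely many similarity classes.
\item If $n=2$, then $Q$ is similar to the principal form of one of the discriminants
\[
-3,\ -4,\ -7,\ -8,\ -11,\ -12,\ -16,\ -19,\ -27,\ -28,\ -43,\ -67,\ -163 .
\]
Conversely, these thirteen forms are zero-free.
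\end{enumerate}
\end{thm}

The proof is completed in Section \ref{sec:proof}.

\begin{remark}
Nothing is assumed about the coefficients of $Q$. The condition $n\geq2$ is needed because $Q=x_1^2$ gives $2\zeta(2s)$. For $n\ge4$ our proof bounds the determinants of the exceptional forms explicitly, but we do not list these forms.
\end{remark}

\begin{example}\label{ex:root2}
By Theorem \ref{thm:main}, the zeta function of $Q=x_1^2+\sqrt2\,x_2^2$ has zeros with $\re s>1$. The values of $Q$ are not multiplicatively independent, even at primitive vectors:
\[
Q(2,1)^2=18+8\sqrt2=Q(0,1)^2\,Q(3,2).
\]
So one cannot produce a zero by prescribing the phases of the terms separately. We return to this form in Example \ref{ex:root2cont}.
\end{example}

The question of which Epstein zeta functions satisfy the Riemann hypothesis goes back to Potter and Titchmarsh \cite{PT}. Davenport and Heilbronn \cite{DH} found zeros with $\re s>1$ for integral binary forms of class number greater than one. Their work has been extended to combinations of Euler products by Saias and Weingartner \cite{SW}, Booker and Thorne \cite{BT} and Righetti \cite{Ri}. In particular, the case of rational binary forms in Theorem \ref{thm:main} follows from \cite{BT}. At the other extreme, almost every form has enough multiplicatively independent values to force zeros with $\re s>n/2$, and Str\"ombergsson and S\"odergren \cite{SS} studied how far to the right these zeros reach. Zeros off the critical line but inside the critical strip are known for various families, see \cite{BG,NP}. For the Hurwitz zeta function, the gap between rational and transcendental parameters was closed by Cassels \cite{Ca61}, using large prime ideal factors. We know of no earlier result that covers all irrational forms, even for $n=2$, or all forms in an odd number of variables. Theorem \ref{thm:main} gives the following answer.

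\begin{cor}\label{cor:RH}
Let $n\ge2$, and suppose that $Q$ is not similar to one of the thirteen binary forms above. Then there is $c>0$ such that, for all large $T$, the function $\zeta_Q$ has at least $cT$ zeros with $\re s>n/4$ and $0<\im s<T$. For each of the thirteen forms, the Riemann hypothesis for $\zeta_Q$ is equivalent to the Riemann hypothesis for the Dedekind zeta function of the corresponding imaginary quadratic field.
\end{cor}

Our starting point is the proof by Alon, Cohen and Vinzant \cite{ACV} that real-rooted exponential polynomials are restrictions of Lee--Yang polynomials. There, almost periodicity carries non-vanishing from a dense line to a whole torus, and the geometry of the amoeba then carries it to a polydisc. In Section \ref{sec:stable} we take the same two steps for $\zeta_Q$. It then suffices to find a zero of one twist of $\zeta_Q$, where a twist may rotate terms, shrink them or delete them.

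The main new step is in Section \ref{sec:pole}. If $Q$ is irrational or $n$ is odd, there are random twists whose pole at $s=n/2$ has a very small but non-zero residue. A small pole has a zero next to it, and a further twist at large primes rotates this zero to the right of the pole. No information about the factorization of individual values $Q(x)$ is needed. The remaining forms are handled in Section \ref{sec:even}.

\medskip
\noindent\textbf{Notation.} We put $k=n/2$. Sums over $x$ or $y$ run over $\Z^n\setminus\{0\}$. The least value of $Q$ on this set is $\lambda_0=Q(x_0)$, and $\Gamma\subset\R_{>0}$ is the multiplicative group generated by all the values. The volume of $\{Q\le1\}$ is $V$. We write $\D$ for the open unit disc and $\T$ for its boundary, and use the convention $0^0=1$. Implied constants may depend on $Q$.

\section{Almost periodicity and stability}\label{sec:stable}

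This section describes the twists that preserve the absence of zeros.

\begin{Def}
A \emph{basic multiplier} is a function on $\Z^n\setminus\{0\}$ of the form
\[
\omega(x)=\chi(Q(x))\prod_{j=1}^{l}z_j^{\,v_j(Q(x))},
\]
where $\chi:\Gamma\to\T$ is a character, $z_j\in\overline\D$, and each $v_j:\Gamma\to\Z$ is a homomorphism with $v_j(Q(x))\ge0$ for all $x$ and $v_j(\lambda_0)=0$. A \emph{multiplier} is a pointwise limit of a sequence of basic multipliers. We set
\[
\zeta_Q(s;\omega)=\sum_x\omega(x)Q(x)^{-s},\qquad \re s>k .
\]
\end{Def}

Products of multipliers are multipliers. Every multiplier depends only on $Q(x)$ and satisfies $|\omega(x_0)|=1$, so $\zeta_Q(s;\omega)$ is not identically zero.

The next lemma is the counterpart of the two steps of \cite{ACV}. Its first step is due to Bohr \cite{Bo}. For ordinary Dirichlet series, compare also \cite{HW}.

\begin{lem}\label{lem:stable}
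If $Q$ is zero-free, then $\zeta_Q(s;\omega)\ne0$ for every multiplier $\omega$ and every $s$ with $\re s>k$.
\end{lem}

\begin{proof}
By dominated convergence and Hurwitz's theorem, the conclusion passes to pointwise limits of multipliers. It holds for $\omega(x)=Q(x)^{-it}$ with $t\in\R$. By Kronecker's theorem, every character of the countable group $\Gamma$ is a pointwise limit of characters $\lambda\mapsto\lambda^{-it}$. So the conclusion holds for $\omega=\chi\circ Q$.

Now fix $\chi,v_1,\dots,v_l$, and let $G(s,z)$ be the series attached to the basic multiplier with parameters $z\in\overline\D^{\,l}$. We show by induction on $j$ that $G(s,z)\neq0$ whenever $z_1,\dots,z_j\in\overline\D$ and $z_{j+1},\dots,z_l\in\T$. For $j=0$ the multiplier is a character.

For the inductive step, fix all coordinates except $z_j$. Then $G(s,\cdot)$ is holomorphic on $\D$, continuous on $\overline\D$, and has no zeros on $\T$. Its winding number along $\T$ is therefore independent of $s$. As $\re s\to\infty$, the function $\lambda_0^sG(s,\cdot)$ tends uniformly to a non-zero constant. Hence the winding number is zero, and $G(s,\cdot)$ has no zeros in $\D$.
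\end{proof}

\section{Twists with a small pole}\label{sec:pole}

Throughout this section $n\ge2$, and we are in one of two cases.
\begin{itemize}
\item[\textbf{I.}] The form $Q$ is not rational. We scale it so that $\lambda_0=1$.
\item[\textbf{II.}] The form $Q$ is rational and $n$ is odd. We scale it to have integer coefficients.
\end{itemize}
In both cases $\lambda_0\geq1$. We will construct a multiplier that violates the conclusion of Lemma \ref{lem:stable}. We begin with a standard sublevel estimate.

\begin{lem}\label{lem:sublevel}
Let $P\ne0$ be a complex form of degree $m$ in $n$ variables, and let $\|P\|$ be the largest modulus of its coefficients. For $N\ge1$ and $\delta>0$, the set
\[
\{x\in\R^n:\ |x|\le N,\ |P(x)|\le\delta\|P\|N^m\}
\]
has volume $O(\delta^{1/m}N^n)$ and contains $O(\delta^{1/m}N^n+N^{n-1})$ integer points. The constants depend only on $n$ and $m$.
\end{lem}

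\begin{proof}
No non-zero form of degree $m$ vanishes on $\{0,\dots,m\}^n$, so some $w$ in this set has $|P(w)|\gg\|P\|$. The polynomial $t\mapsto P(x+tw)$ has leading coefficient $P(w)$. If $x+tw$ lies in our set, then $t$ is within $O(\delta^{1/m}N)$ of one of its $m$ roots. Now integrate over the lines parallel to $w$, or sum over the $O(N^{n-1})$ progressions $x+\Z w\subset\Z^n$ that meet the ball.
\end{proof}

We next define a random multiplier $\varphi$, depending on a large parameter $q$, and a number $M(\varphi)$ that will turn out to be its mean value.

In Case I, let $F$ be the field generated by the coefficients of $Q$ and, if $n=2$, by a square root of its discriminant. Some coefficient is irrational, so we can fix an embedding $\tau:F\to\C$ that moves it. Let $Q^\tau$ be the form obtained by applying $\tau$ to the coefficients, and put
\[
g(x)=\log\frac{|Q^\tau(x)|}{Q(x)} .
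\]
This function is homogeneous of degree zero and bounded above. It is finite at non-zero integer points and almost everywhere on $\R^n$. Choose $\theta\in[-q,q]$ at random with density $q^{-1}(1-|\theta|/q)$, and set
\[
\varphi(x)=e^{i\theta g(x)},\qquad M(\varphi)=\frac1V\int_{Q\le1}e^{i\theta g(x)}\,dx .
\]
This is the multiplier given by the character $\lambda\mapsto(|\tau\lambda|/\lambda)^{i\theta}$ of $\Gamma$.

In Case II, let $p_1<p_2<\cdots$ be the primes congruent to $1$ modulo $4$ that do not divide $\lambda_0$ and modulo which $Q$ is non-degenerate. The parameter $q$ runs through the products $p_1\cdots p_m$. Choose a divisor $b$ of $q$ uniformly at random, and use the Jacobi symbol to set
\[
\varphi(x)=\Big(\frac{Q(x)}{b}\Big),\qquad M(\varphi)=\prod_{p\mid b}R_p,\qquad R_p=p^{-n}\sum_{a\in(\Z/p\Z)^n}\Big(\frac{Q(a)}p\Big).
\]
This is a multiplier, since $(\frac\lambda p)$ is the product of the character $(\frac{\lambda p^{-\ord_p\lambda}}{p})$ and $0^{\ord_p\lambda}$.

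\begin{lem}\label{lem:family}
Let $W(x,y)=\E\,\varphi(x)\overline{\varphi(y)}$. In both cases:
\begin{enumerate}
\item $M(\varphi)\ne0$ almost surely;
\item $0\le W(x,y)\le1$ and $W(x_0,x_0)=1$;
\item uniformly in $x$, in $q\geq2$ and in $Y\ge2$,
\[
\sum_{Q(y)\le Y}W(x,y)\ll \frac{Y^k}{(\log\min(Y,q))^{10}} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Case I.} By Lemma \ref{lem:sublevel}, the function $e^{|g|/4}$ is integrable on $\{Q\le1\}$. So $M(\varphi)$ is a real analytic function of $\theta$. It equals $1$ at $\theta=0$, which proves (1). We have
\[
W(x,y)=\Big(\frac{\sin(qt/2)}{qt/2}\Big)^2,\qquad t=g(x)-g(y),
\]
which proves (2).

For (3), we first check that the real quartic form $|Q^\tau|^2=Q^\tau\,\overline{Q^\tau}$ is not a multiple of $Q^2$. Otherwise $Q^\tau$ divides $Q^2$. As $Q^\tau$ has rank $n\ge2$, it is squarefree, so it is proportional to $Q$. Evaluating at $x_0$ gives $Q^\tau=Q$, contrary to the choice of $\tau$. It follows that the quartic forms $P_x=|Q^\tau|^2-e^{2g(x)}Q^2$ satisfy $\|P_x\|\gg1$ uniformly in $x$.

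If $|g(x)-g(y)|>q^{-1/2}$, then $W(x,y)\le4/q$. Every other $y$ with $Q(y)\le Y$ satisfies $|P_x(y)|\ll q^{-1/2}Y^2$, because $g$ is bounded above. By Lemma \ref{lem:sublevel}, the sum in (3) is $O(Y^k(q^{-1/8}+Y^{-1/2}))$.

\emph{Case II.} Since $n$ is odd, for $t\not\equiv0$ the congruence $Q(a)\equiv t \pmod p$ has $p^{n-1}\pm(\frac tp)p^{(n-1)/2}$ solutions, with a sign independent of $t$. Hence $R_p=\pm(p-1)p^{-(n+1)/2}$, so $0<|R_p|<1/p$. This proves (1). Part (2) follows from
\[
W(x,y)=\prod_{p\mid q}\frac12\Big(1+\Big(\frac{Q(x)Q(y)}p\Big)\Big).
\]
Each factor lies in $[0,1]$, and its mean over $y$ modulo $p$ is at most $\frac12(1+\frac1p)\le\frac35$. Let $j\le m$ be maximal with $p_1\cdots p_j\le Y^{1/2}$. Keep only the first $j$ factors, and cover $\{Q\le Y\}$ by cubes of side $p_1\cdots p_j$. This bounds the sum in (3) by $O(Y^k(3/5)^j)$. Finally, $\log\min(Y,q)\ll\log(p_1\cdots p_{j+1})\ll(j+1)^2$.
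\end{proof}

\begin{example}[Example \ref{ex:root2} continued]\label{ex:root2cont}
Here $Q^\tau=x_1^2-\sqrt2\,x_2^2$. In polar coordinates for $(x_1,2^{1/4}x_2)$, with angle $t$, we have $g=\log|\cos 2t|$. In terms of Euler's gamma function,
\[
M(\varphi)=\frac{\Gamma(\frac{1+i\theta}2)}{\sqrt\pi\,\Gamma(1+\frac{i\theta}2)} .
\]
This never vanishes, and it has order $|\theta|^{-1/2}$ for large $\theta$. So the twist keeps its pole at $s=1$, while the residue tends to zero.
\end{example}

The next lemma supplies characters that turn the residue without changing the first terms of the series.

\begin{lem}\label{lem:rotate}
For every $Y_0\geq\lambda_0$ there are four multipliers $\eta_0,\dots,\eta_3$ of the form
\[
\eta_j(x)=\prod_{p\in T_j}i^{\,\ord_pQ_p(x)},
\]
where $T_j$ is a finite set of odd primes, all congruent to $3$ modulo $4$ in Case II, and $Q_p$ is a quadratic form over $\Z_p$. They have the following properties.
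\begin{enumerate}
\item $\eta_j(x)=1$ whenever $Q(x)\le Y_0$.
\item The set $\{a\in\Z_p^n:\ord_pQ_p(a)\ge l\}$ has measure at most $(l+2)p^{-l}$.
\item The number $M(\eta_j)=\prod_{p\in T_j}\int_{\Z_p^n}i^{\,\ord_pQ_p(a)}\,da$ is non-zero, and its argument is within $\pi/12$ of $j\pi/2$.
\end{enumerate}
\end{lem}

\begin{proof}
In Case II put $F=\Q$. Let $A\subset F$ be the ring generated by $1/2$, the coefficients of $Q$, the inverse of its determinant, the inverses of the values $Q(x)\le Y_0$ and, if $n=2$, the square root of the discriminant. We claim that there is a set $\mathcal P$ of primes with $\sum_{p\in\mathcal P}1/p=\infty$, and for each $p\in\mathcal P$ an embedding $\iota_p:F\to\Q_p$ with $\iota_p(A)\subset\Z_p$. In Case II, take all large primes congruent to $3$ modulo $4$.

In Case I we follow the proof of Cassels's embedding theorem \cite{Ca76}. Write $F=\Q(t_1,\dots,t_r)(\xi)$, where the $t_i$ are algebraically independent and $\xi$ has a monic minimal polynomial $f\in\Z[t][X]$. Choose a non-zero multiple $U\in\Z[t]$ of the discriminant of $f$ with $A\subset\Z[t,\xi,1/U]$, and choose $a\in\Z^r$ with $U(a)\neq0$. Let $\mathcal P$ consist of the primes $p\nmid U(a)$ modulo which $f(a,X)$ has a root. By Chebotarev's theorem, their reciprocals have divergent sum. For $p\in\mathcal P$, send the $t_i$ to algebraically independent elements of $\Z_p$ congruent to the $a_i$. The root modulo $p$ is simple, so Hensel's lemma provides an image of $\xi$ in $\Z_p$. This proves the claim.

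Let $Q_p=\iota_p(Q)$. The map $\lambda\mapsto i^{\,\ord_p\iota_p(\lambda)}$ is a character of $\Gamma$ that is trivial on the values up to $Y_0$. This gives (1) for any choice of the sets $T_j\subset\mathcal P$.

Modulo $p$, the form $Q_p$ is non-degenerate, and it splits if $n=2$. So the proportion $\alpha_p$ of vectors modulo $p$ at which it vanishes lies in $[\frac1{2p},\frac2p]$. By Hensel's lemma, for $l\geq1$ the primitive vectors with $\ord_pQ_p\ge l$ have measure at most $2p^{-l}$. Sorting all vectors by the power of $p$ dividing them, we bound the measure in (2) by
\[
\sum_{0\le h<l/2}p^{-nh}\cdot2p^{-(l-2h)}+p^{-nl/2}\le(l+2)p^{-l}.
\]
Consequently
\[
\int_{\Z_p^n}i^{\,\ord_pQ_p(a)}\,da=1+(i-1)\alpha_p+O(p^{-2}).
\]
For large $p\in\mathcal P$ this number is non-zero, with argument between $\frac1{4p}$ and $\frac4p$. These arguments tend to zero and have divergent sum, so we can choose the $T_j$ to satisfy (3).
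\end{proof}

\begin{lem}\label{lem:count}
Let $\eta$ be the constant $1$, with $M(\eta)=1$, or one of the multipliers of Lemma \ref{lem:rotate}. There is $c>0$ such that
\[
\sum_{Q(x)\le Y}\varphi(x)\eta(x)=V\,M(\varphi)M(\eta)\,Y^k+O(qY^{k-c})\qquad(Y\ge1).
\]
The exponent $c$ and the implied constant may depend on $\eta$, but not on $q$, $\varphi$ or $Y$.
\end{lem}

\begin{proof}
Put $N=Y^{1/2}$. If $c\le1/20$, the estimate is trivial unless $q\le N^{1/10}$, which we now assume. Let $P$ be the product of the primes occurring in $\eta$, and let $l=\lfloor\log N/(10\log 2P)\rfloor$. Replace each exponent $\ord_pQ_p(x)$ in $\eta$ by its minimum with $l$. This gives a function $\eta'$ of period $P^l\le N^{1/10}$. By Lemma \ref{lem:rotate}(2), it agrees with $\eta$ outside a set of the same period and of density $O(N^{-c'})$, for some $c'>0$. So we may replace $\eta$ by $\eta'$, and $M(\eta)$ by the mean of $\eta'$.

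Tile $\R^n$ by half-open cubes of side $L\le N^{1/5}$, where $L=P^l$ in Case I and $L=bP^l$ in Case II. The cubes that meet the boundary of $\{Q\le Y\}$ have total volume $O(N^{n-4/5})$, and we discard them. In Case II the integers $b$ and $P$ are coprime, so the mean of $\varphi\eta'$ on each cube is the product of the two means. This finishes Case II.

In Case I we also discard the cubes containing a point with $|Q^\tau|\le N^{9/5}$. On such a cube $|Q^\tau|\ll N^{9/5}$, so by Lemma \ref{lem:sublevel} their total volume is $O(N^{n-1/10})$. On each remaining cube $Q\gg|Q^\tau|>N^{9/5}$, and hence $|\nabla g|\ll N^{-4/5}$. There $\varphi$ varies by $O(qLN^{-4/5})=O(N^{-1/2})$. The sum of $\varphi\eta'$ over the cube is therefore the mean of $\eta'$ times the integral of $\varphi$, up to $O(L^nN^{-1/2})$. Summing over the cubes and using the homogeneity of $g$ completes the proof.
\end{proof}

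\begin{prop}\label{prop:pole}
In Cases I and II, the form $Q$ is not zero-free.
\end{prop}

\begin{proof}
\emph{Step 1: two second moments.} Apply Lemma \ref{lem:count} with $\eta=1$ and let $Y\to\infty$ with $q$ fixed. Together with Lemma \ref{lem:family}(3), this gives
\[
\E|M(\varphi)|^2=\lim_{Y\to\infty}(VY^k)^{-2}\sum_{Q(x),Q(y)\le Y}W(x,y)\ll(\log q)^{-10}.
\]
So, with probability tending to $1$ as $q\to\infty$,
\begin{equation}\label{eq:small}
0<|M(\varphi)|\le(\log q)^{-4}.
\end{equation}
Next let $2\le Y_0\le Y$. If $Y_0<Q(x)\le Y$, a dyadic decomposition and Lemma \ref{lem:family}(3) give
\[
\sum_{Q(x)\le Q(y)\le Y}\frac{W(x,y)}{Q(y)^k}\ll\frac1{(\log Q(x))^{9}}+\frac{\log Y}{(\log q)^{10}} .
\]
Multiply by $Q(x)^{-k}$ and sum over $x$. For any non-random function $\eta$ with $|\eta|\le1$ we obtain
\begin{equation}\label{eq:tail}
\E\Big|\sum_{Y_0<Q(x)\le Y}\frac{\varphi(x)\eta(x)}{Q(x)^k}\Big|^2\le C_0\Big(\frac1{(\log Y_0)^8}+\frac{(\log Y)^2}{(\log q)^{10}}\Big),
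\end{equation}
where $C_0$ is independent of $\eta$, $q$, $Y_0$ and $Y$.

\emph{Step 2: choosing the multiplier.} For $q\ge Y_0\ge\max(2,\lambda_0)$, let
\[
H=\sum_{Q(x)\le Y_0}\varphi(x)Q(x)^{-k},\qquad h=\tfrac12\lambda_0^{-k}.
\]
By \eqref{eq:tail}, applied to the range $2<Q(x)\le Y_0$, we have $\E|H|^2\le C_1$ with $C_1$ independent of $q$ and $Y_0$. By Lemma \ref{lem:family}(2),
\[
\E|H|\ge\sum_{Q(x)\le Y_0}W(x,x_0)Q(x)^{-k}\ge2h .
\]
The Cauchy--Schwarz inequality now gives $\PP(|H|\ge h)\ge\delta$, where $\delta=h^2/C_1$.

Fix $Y_0$ so large that $64h^{-2}C_0(\log Y_0)^{-8}\le\delta/2$. Then fix $\eta_0,\dots,\eta_3$ as in Lemma \ref{lem:rotate}, and an exponent $c\leq1$ for which Lemma \ref{lem:count} holds for all four. Only $q$ varies from now on. Put $Y=q^{2/c}$ and
\[
B_j=\sum_{Q(x)\le Y}\varphi(x)\eta_j(x)Q(x)^{-k}.
\]
By Lemma \ref{lem:rotate}(1), $B_j-H$ is the sum in \eqref{eq:tail} with $\eta=\eta_j$. By Chebyshev's inequality, the probability that $|B_j-H|>h/4$ for some $j$ is at most $\delta/2+o(1)$. So for each large $q$ we can choose $\varphi$ satisfying \eqref{eq:small} and
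\[
|H|\ge h,\qquad |B_j-H|\le h/4\quad(j=0,1,2,3).
\]
By Lemma \ref{lem:rotate}(3), we can then choose $j$ such that $-M(\varphi)M(\eta_j)/H$ has argument in $[-\pi/3,\pi/3]$. Set
\[
\omega=\varphi\eta_j,\qquad B=B_j,\qquad R=kV M(\varphi)M(\eta_j),\qquad u_0=-R/B .
\]
Since $\arcsin(1/4)<\pi/12$, we have
\[
|B|\ge3h/4,\qquad |\arg u_0|\le5\pi/12,\qquad R\neq0,\qquad |R|+|u_0|\ll(\log q)^{-4}.
\]

\emph{Step 3: the zero.} As $\cos(5\pi/12)>1/5$, the closed disc $\Delta=\{u:|u-u_0|\le|u_0|/5\}$ lies in the half-plane $\re u>0$. For $u\in\Delta$, Lemma \ref{lem:count} and partial summation give
\[
\sum_{Q(x)>Y}\frac{\omega(x)}{Q(x)^{k+u}}=\frac{R\,Y^{-u}}{u}+O(qY^{-c})=\frac Ru+O\big(|R|\log q+q^{-1}\big).
\]
The terms with $Q(x)\le Y$ add up to $B+O(|u|\log^2q)$. Hence, uniformly on $\Delta$,
\[
\zeta_Q(k+u;\omega)=B\,\frac{u-u_0}{u}+o(1)\qquad(q\to\infty).
\]
The main term vanishes at $u_0$ and has modulus at least $h/8$ on $\partial\Delta$. By Rouch\'e's theorem, $\zeta_Q(k+u;\omega)$ has a zero in $\Delta$ once $q$ is large. By Lemma \ref{lem:stable}, $Q$ is not zero-free.
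\end{proof}

\section{Rational forms in an even number of variables}\label{sec:even}

Here $k\geq1$ is an integer and $Q(x)=\frac12x^{T}Ax$ is integral and primitive. Put $d=\det A$. We first recall the facts about modular forms that we need; see \cite{DS05,Iw,Mi}.

The theta series of $Q$ is a modular form of weight $k$ for $\Gamma_0(2d)$. Its character is induced by the primitive real character $\epsilon$ of the field $\Q(\sqrt{(-1)^kd})$. Expanding it in Eisenstein series and newforms gives
\begin{equation}\label{eq:decomp}
\zeta_Q(s)=\sum_{j=1}^JD_j(s)L_j(s),
\end{equation}
where the $D_j$ are non-zero Dirichlet polynomials supported on the divisors of $2d$, and the $L_j$ are distinct. Each $L_j$ is either the $L$-function of a newform or a product $L(s-k+1,\alpha_j)L(s,\beta_j)$. In the second case $\alpha_j$ and $\beta_j$ are primitive characters with conductors dividing $2d$, and $\alpha_j\beta_j=\epsilon$ on integers coprime to $2d$. The Euler factor of $L_j$ at $p\nmid2d$ is
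\[
\big(1-b_j(p)p^{k-1-s}+\epsilon(p)p^{k-1-2s}\big)^{-1},
\]
and all Euler factors are finite and non-zero for $\re s\geq k$. By strong multiplicity one, two different $L_j$ differ at infinitely many primes.

Suppose $k\ge2$. Then $b_j(p)\to0$ for newforms, by Deligne's bound \cite{De}, while $b_j(p)-\alpha_j(p)\to0$ for Eisenstein series. Suppose instead that $k=1$. Then by \cite{DeSe} the $L_j$ are the Artin $L$-functions of pairwise non-isomorphic representations of one finite Galois group, and $b_j(p)$ is the trace of Frobenius.

The proof below uses the idea of \cite{DH,SW,BT} that different Euler products can be moved independently. Lemma \ref{lem:stable} shortens the argument, because it allows us to delete all but finitely many primes.

\begin{prop}\label{prop:even}
If $Q$ is zero-free, then $\zeta_Q(s)=D(s)\zeta(s-k+1)L(s,\epsilon)$, where $D$ is a Dirichlet polynomial supported on the divisors of $2d$.
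\end{prop}

\begin{proof}
Let $S$ be the set of primes dividing $2d\lambda_0$, and let $L_{j,S}$ be the product of the Euler factors of $L_j$ at these primes. Choose $s_0$ with $\re s_0=k$ such that every $c_j=D_j(s_0)L_{j,S}(s_0)$ is non-zero. For a finite set $T$ of primes outside $S$ and $z\in\D^T$, put
\[
E_{j,T}(z)=\prod_{p\in T}\big(1-b_j(p)p^{-1}z_p+\epsilon(p)p^{-k-1}z_p^2\big)^{-1},\qquad G_T=\sum_jc_jE_{j,T}.
\]
The completely multiplicative function that equals $1$ at the primes of $S$, equals $z_pp^{\,i\im s_0}$ at $p\in T$, and vanishes at all other primes defines a multiplier $\omega$. As $s\to s_0$ from the right, $\zeta_Q(s;\omega)$ tends to $G_T(z)$, uniformly in $z$. By Lemma \ref{lem:stable} and Hurwitz's theorem, $G_T$ either has no zeros on $\D^T$ or vanishes identically.

Fix $T_0$ so that the vectors $(b_j(p))_{p\in T_0}$ are distinct for distinct $j$. The function $E_{j,T_0}$ is an eigenvector of each operator
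\[
f\longmapsto\frac{f-f|_{z_p=0}}{z_p}+\epsilon(p)p^{-k-1}z_pf\qquad(p\in T_0),
\]
with eigenvalue $b_j(p)/p$. So the functions $E_{j,T_0}$ are linearly independent.

Call $\gamma\in\C^J$ a \emph{limit vector} if $(b_j(p))_j\to\gamma$ along a set $\mathcal P$ of primes with $\sum_{p\in\mathcal P}1/p=\infty$. We claim that all coordinates of a limit vector are equal. Given $\rho>0$, choose finite sets $T_1\subset\mathcal P$ with $\min T_1\to\infty$ and $\sum_{p\in T_1}1/p\to\rho$. In $G_{T_0\cup T_1}$, substitute $z_p=t/\rho$ for all $p\in T_1$. The resulting functions converge uniformly on $\D^{T_0}\times\{|t|<\rho\}$ to
\[
\Phi(z,t)=\sum_jc_jE_{j,T_0}(z)\,e^{\gamma_jt}.
\]
By linear independence, $\Phi$ is not identically zero. By Hurwitz's theorem it has no zeros for $|t|<\rho$, and $\rho$ was arbitrary. Now group the terms of $\Phi$ by the value of $\gamma_j$, and choose $z$ at which no group vanishes. An exponential sum in $t$ with two or more distinct frequencies has a complex zero. So there is only one group, as claimed.

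If $k=1$, then by Chebotarev's theorem the traces of any element of the Galois group form a limit vector. The representations therefore have the same character, and $J=1$.

If $k\ge2$, every class $a$ coprime to $2d$ gives a limit vector, with coordinates $\alpha_j(a)$ for Eisenstein series and $0$ for newforms. An Eisenstein series occurs in \eqref{eq:decomp}, because $\zeta_Q$ has a pole. So no newform occurs, all the $\alpha_j$ coincide, and again $J=1$.

In both cases the pole at $s=k$ forces $L_1(s)=\zeta(s-k+1)L(s,\epsilon)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Propositions \ref{prop:pole} and \ref{prop:even}. We keep the notation of Section \ref{sec:even}, and let $r(m)$ be the number of representations of $m$ by $Q$. Since $D$ is supported on the divisors of $2d$,
\begin{equation}\label{eq:reps}
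r(m)=r(1)\sum_{a\mid m}\epsilon(m/a)\,a^{k-1}\qquad\text{if }\gcd(m,2d)=1 .
\end{equation}
A primitive form represents some integer coprime to $2d$. Hence $r(1)\ne0$, and so $r(1)\geq2$.

Suppose that $k\ge2$. The residue of $\zeta_Q$ at $s=k$ is $kV=(2\pi)^k/((k-1)!\sqrt d)$. It is at least the residue of the subseries over those $m$ coprime to $2d$. By \eqref{eq:reps},
\[
\frac{(2\pi)^k}{(k-1)!\,\sqrt d}\ \ge\ 2\prod_{p\mid2d}\Big(1-\frac1p\Big)\prod_{p\nmid2d}\Big(1-\frac{\epsilon(p)}{p^k}\Big)^{-1}\ \ge\ \frac6{\pi^2}\prod_{p\mid d,\ p>2}\Big(1-\frac1p\Big).
\]
The quantity $\sqrt d\prod_{p\mid d,\,p>2}(1-1/p)$ is at least $1$ and tends to infinity with $d$. On the other hand, $(2\pi)^k/(k-1)!<1/4$ for $k\ge19$. So $k\le18$ and $d$ is bounded. There are finitely many classes of positive definite integral forms of given rank and determinant. This proves (2) for $n\ge4$.

Suppose that $k=1$, so that $Q$ has discriminant $-d$. Since $r(1)>0$, it is the principal form. By \eqref{eq:reps}, it represents every prime $p\nmid2d$ with $\epsilon(p)=1$. Every primitive positive form of discriminant $-d$ represents such a prime, and two forms of the same discriminant that represent the same prime are equivalent under $\mathrm{GL}_2(\Z)$. So the class number is one. By the theorem of Heegner, Baker and Stark, $-d$ is one of the thirteen listed discriminants. See \cite{Cox} for these facts.

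Conversely, let $Q$ be one of the thirteen forms. It is the norm form of an order $\mathcal O$ in $K=\Q(\sqrt{-d})$. Let $w$ be the number of units of $\mathcal O_K$. If $\mathcal O=\mathcal O_K$, then $\zeta_Q=w\zeta_K$.

For $d=12,16,27,28$ we have $\mathcal O=\Z+f\mathcal O_K$, with $f=2,2,3,2$ respectively. The non-zero elements of $f\mathcal O_K$ contribute $wf^{-2s}\zeta_K(s)$. The other non-zero elements of $\mathcal O$ are coprime to $f$, and since the class number is one, they generate each ideal of $\mathcal O_K$ coprime to $f$ exactly twice. In all four cases $\epsilon(f)+w/2=f$. Therefore
\begin{equation}\label{eq:order}
\zeta_Q(s)=2\zeta_K(s)\big(1-(1+\epsilon(f))f^{-s}+f^{1-2s}\big).
\end{equation}
As $(1+\epsilon(f))^2<4f$, all zeros of the last factor lie on $\re s=1/2$. So $Q$ is zero-free. This proves (3) and completes (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RH}]
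Suppose that $\zeta_Q$ has a zero with $\re s>k$. Choose a closed disc around it, inside this half-plane, with no zeros on its boundary. By almost periodicity, there is a relatively dense set of $t\in\R$ for which $|\zeta_Q(s+it)-\zeta_Q(s)|<|\zeta_Q(s)|$ on that boundary. Rouch\'e's theorem then gives at least $cT$ zeros up to height $T$.

If $Q$ is zero-free and $n\ge3$, then $k\geq2$. By Theorem \ref{thm:main}(1), $\zeta_Q$ vanishes at every non-real zero of $\zeta(s-k+1)$. At least half of these zeros have real part at least $k-\frac12>\frac k2$, and their number up to height $T$ is of order $T\log T$.

The only remaining forms are the thirteen binary ones. For these, the assertion follows from $\zeta_Q=w\zeta_K$ and \eqref{eq:order}.
\end{proof}

\end{document}
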